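\documentclass[twoside]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\a{\alpha}\def\b{\beta}\def\e{\varepsilon}\def\vt{\vartheta}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\T{\mathbb T}
\def\cR{\mathcal R}\def\re{\operatorname{Re}}

\begin{document}
\title{Lifetime of the normal form integrals of periodic FPU chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Henrici and Kappeler proved that periodic FPU chains with an even number $N$ of particles have a completely integrable normal form of order four. We study how long its integrals survive in the full chain. For all large even $N$ and an explicit class of potentials, including the $\a$- and the $\b$-chain, we find solutions of energy $\e^2$ along which one of the integrals changes by an amount of order $\e^2$ in time $O(\e^{-4}|\log\e|)$. This time is optimal up to the logarithm when there are no resonant terms of order five, for instance for the $\b$-chain or for $N=2^m$. Odd chains and chains with Dirichlet boundary conditions behave in the opposite way. For almost all values of the cubic and quartic coefficients, convex or not, all actions of all small solutions are stable for exponentially long times.
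\end{abstract}

\section{Introduction}

The periodic chain of Fermi, Pasta, and Ulam \cite{fpu} has the Hamiltonian
\[
H_V=\sum_{n\in\Z/N\Z}\Big(\frac{p_n^2}{2}+V(r_n)\Big),\qquad r_n=q_{n+1}-q_n,
\]
with a smooth potential
\[
V(r)=\frac{r^2}{2}+\frac{\a r^3}{3!}+\frac{\b r^4}{4!}+\frac{\gamma r^5}{5!}+\frac{\delta r^6}{6!}+\dots
\]
The \emph{$\a$-chain} and the \emph{$\b$-chain} are those for which $\a$, respectively $\b$, is the only nonzero anharmonic coefficient. We work on the subspace $\sum q_n=\sum p_n=0$. With $s_k=|\sin\frac{k\pi}{N}|$, it carries complex canonical coordinates $a_k$, $0\ne k\in\Z/N\Z$, such that
\[
r_n=\frac1{\sqrt N}\sum_k\sqrt{s_k}\,\big(a_ke^{2\pi ikn/N}+\bar a_ke^{-2\pi ikn/N}\big),\qquad \dot a_k=-i\,\frac{\partial H_V}{\partial\bar a_k}.
\]
Set
\[
I_k=|a_k|^2,\quad A_k=I_k+I_{-k},\quad w_k=a_k\bar a_{-k},\quad d_k=-\a^2+(\b-\a^2)s_k^2 .
\]
The quadratic part of $H_V$ is $H_2=\sum2s_kI_k$.

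Let $N$ be even. By \cite{hk1,hk2}, a canonical transformation tangent to the identity brings $H_V$ to the form $H_2+Z_4+O(|a|^5)$, where
\begin{equation}\label{z4}
Z_4=Z^A+\frac1{2N}\sum_{1\le k<\frac N2}d_k|w_k|^2+\frac{\b-\a^2}{N}\sum_{1\le k\le\frac N4}s_{2k}\re\big(w_kw_{\frac N2-k}\big).
\end{equation}
Here $Z^A$ is a quadratic form in the $A_k$, and the term $k=N/4$ of the last sum, if present, has weight $1/4$. (The coordinates of \cite{hk2} differ from ours by constant phase factors.) The main result of \cite{hk2} is that $H_2+Z_4$ is completely integrable. Its integrals are the $A_k$, the sums $I_k+I_{N/2+k}$ with $1\le k<N/4$, and certain quartic polynomials $K_k$. We call them the \emph{normal form integrals}.

At energy $\e^2$ this result controls the normal form integrals for times $o(\e^{-3})$. It leaves open whether they persist for exponentially long times, as Nekhoroshev's theory would suggest. We show that they do not, and we find the correct time scale.

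For $l=1,2$ define
\begin{equation}\label{gamma}
\Gamma_l=\delta-7\a\gamma+13\a^2\b-7\a^4-(\b-\a^2)(\b-2\a^2)\Big(4+\frac{1}{2\cos\frac\pi N\cos\frac{l\pi}N\cos\frac{(l+1)\pi}N}\Big).
\end{equation}
Our assumption on the potential is
\begin{equation}\label{hyp}
|\b-3\a^2|>2s_2|\b-\a^2|>0,\qquad d_2d_3\ne0,\qquad\Gamma_1\Gamma_2\neq0 .
\end{equation}
We also need an arithmetic condition on $N$, called \emph{admissibility} and defined in section \ref{secres}. It holds for $N=2^m\ge32$, for $N=2p$ with $p\ge11$ prime, and for every even $N$ larger than an absolute constant.

\begin{theorem}\label{drift}
Let $N$ be admissible, let $V$ satisfy \eqref{hyp}, and put $\mathcal F=I_3+I_{N/2+3}$. There are $c,C>0$ such that for every sufficiently small $\e>0$ there is a solution near the equilibrium with $H_V\le\e^2$ and a time $T$ with
\[
|\mathcal F(T)-\mathcal F(0)|\ge c\,\e^2,\qquad 0<T\le C\e^{-4}\log(1/\e).
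\]
\end{theorem}

\emph{Remark:} The $\a$-chain and the $\b$-chain satisfy \eqref{hyp} for every admissible $N$, since both have $\Gamma_l<0$. Any fixed $V$ with $\b\notin\{\a^2,3\a^2\}$ and $(\b,\delta)\ne(2\a^2,7\a\gamma-19\a^4)$ satisfies \eqref{hyp} for all large $N$, since the product of cosines in \eqref{gamma} is strictly increasing in $N$. The condition $\b\ne\a^2$ cannot be dropped. If $V$ is analytic and $\b=\a^2\neq0$, then $Z_4=\frac{\a^2}{4N}\sum I_k^2$ and Proposition \ref{nek} below gives exponential stability.

\medskip
The exponent $4$ is optimal in the following cases.

\begin{theorem}\label{lower}
Let $N$ be even. Assume that $\a=\gamma=0$, or that $N=2^m$, or that $N=2p$ with $p\geq 11$ prime. Then $H_2+Z_4$ is a normal form of $H_V$ up to order five. Along every solution near the equilibrium with $H_V\le\e^2$, each normal form integral $\mathcal G$ of degree $d$ satisfies
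\[
|\mathcal G(t)-\mathcal G(0)|\le C\e^d(\e+\e^4|t|).
\]
\end{theorem}

When both theorems apply, five is exactly the order to which the integrals of \cite{hk2} can be continued. Indeed, by Theorem \ref{drift}, no function $\mathcal F+O(|a|^3)$ commutes with $H_V$ up to $O(|a|^7)$.

For odd $N$, and for chains with Dirichlet boundary conditions, $H_V$ has a Birkhoff normal form of order four \cite{hk1,hk2}, whose integrals are the actions $I_k$ of the normal modes. We call such a chain \emph{exponentially stable} if there is $b>0$ such that, for small $\e$, all solutions near the equilibrium with energy at most $\e^2$ satisfy
\[
|I_k(t)-I_k(0)|\le\e^{2+b}\qquad\text{for all $k$ and all }|t|\le\exp(\e^{-b}).
\]
In \cite{hk1,hk2}, Nekhoroshev's theorem is applied for $\b$ in the interval around $\a^2$ on which the normal form is convex. This restriction can be removed up to a null set.

\begin{theorem}\label{stable}
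There is a set $\mathcal X\subset\R$ of measure zero with the following property. If $V$ is real analytic, $\a\neq0$, and $\b/\a^2\notin\mathcal X$, then all odd periodic chains and all Dirichlet chains with at least three moving particles are exponentially stable. The odd periodic $\a$- and $\b$-chains are exponentially stable as well.
\end{theorem}

\begin{cor}
For almost every $(\a,\b)$ and every analytic $V$ with these coefficients, the stability time of a long periodic chain is decided by the parity of $N$. It is exponential in a power of $1/\e$ for all odd $N$, and $O(\e^{-4}|\log\e|)$ for all large even $N$. The same holds for the $\a$-chain and the $\b$-chain.
\end{cor}

All constants depend on $N$ and $V$, and nothing is claimed about the thermodynamic limit. We do not decide whether the logarithm in Theorem \ref{drift} is necessary, nor what happens for $\b=3\a^2$.

\medskip
\emph{Related work:} Integrability of the normal form of the even $\b$-chain, and the use of lattice symmetries, are due to Rink \cite{rink1}. Hyperbolic orbits of the normal form were studied in \cite{rink2,hk2}. Exact resonances of orders five and six were analysed in \cite{bhlo}, and their effect was studied by wave turbulence methods and numerically in \cite{ovpl,clb}. The survey \cite[Section 3.1]{bcm} states an exponential estimate for the Toda actions of the periodic chain without a restriction on $N$. These actions are $I_k+O(|a|^3)$, so Theorem \ref{drift} shows that the estimate cannot hold in that form for even $N$.

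The mechanism behind Theorem \ref{drift} is Arnold diffusion \cite{arnold} in an a priori unstable system \cite{cg}. For such systems with a perturbation of size $\mu$, drift in time $\mu^{-1}|\log\mu|$ was obtained by Berti, Biasco, and Bolle \cite{bbb} and by Treschev \cite{tre}. Section \ref{secsep} follows the separatrix map approach of \cite{tre}. We give a complete proof because we must allow for non-Hamiltonian errors. Diffusion in lattices of pendula with specially constructed couplings was proved in \cite{kls,gg}. In our problem the coupling is prescribed and has to be computed.

The nondegeneracy condition behind Theorem \ref{stable} is the quadratic case of the Diophantine Morse condition of Niederman \cite{nie} and of Bounemoura and Niederman \cite{bn}, and the induction in section \ref{secodd} follows their scheme. The last assertion of Theorem \ref{stable} reduces to the convex case treated in \cite{fgb,poe}.

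\section{Resonances of higher order}\label{secres}

Put $x=\pi/N$. For $1\le k\le N-1$, assign the angle $kx$ to the variable $a_k$ and the angle $-kx$ to $\bar a_k$. In the linear chain, the variable with angle $\vt$ multiplies the wave $e^{i(2\vt n-2t\sin\vt)}$. A monomial whose factors have angles $\vt_j$ is \emph{resonant} if
\[
\sum\sin\vt_j=0\qquad\text{and}\qquad\sum\vt_j\in\pi\Z .
\]
The usual normalization by Lie series commutes with the shift $n\mapsto n+1$ \cite{rink1}. It therefore brings $H_V$ to the form
\begin{equation}\label{nf}
H_2+Z_4+Z_5+\dots+Z_9+O(|a|^{10}),
\end{equation}
where $Z_j$ is a combination of resonant monomials of degree $j$. There are no cubic terms, because
\begin{equation}\label{three}
(\sin\vt+\sin\vt')^2-\sin^2(\vt+\vt')=4\sin^2\tfrac{\vt+\vt'}2\,\sin\vt\,\sin\vt'.
\end{equation}
Consequently $Z_4$ is independent of all choices and is given by \eqref{z4}.

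A resonant monomial gives an integer relation $\sum_{k=1}^{N/2}n_ks_k=0$, with $\sum|n_k|$ at most its degree. All $n_k$ vanish exactly when the monomial is a product of factors $I_k$ and $w_k$. We then call it \emph{paired}. We call the modes $\pm1,\pm2,\pm3,\pm(\frac N2-1)$ \emph{inner} and the others \emph{outer}. A paired monomial has even degree and an even number of outer factors.

An even number $N\ge20$ is \emph{admissible} if
\begin{itemize}
\item[(A1)] every resonant monomial of degree at most nine with at most one outer factor is paired;
\item[(A2)] if a resonant monomial of degree five has exactly two outer factors, then they are of the form $a_j$, $\bar a_l$.
\end{itemize}

\begin{lemma}\label{adm}
If $N=2^m$, or $N=2p$ with $p\ge11$ prime, then all resonant monomials of degree at most nine are paired. Moreover, every sufficiently large even $N$ is admissible.
\end{lemma}

\begin{proof}
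The numbers $s_1,\dots,s_{N/2}$ are the $\cos jx$, $0\le j<N/2$. They span the field $\Q(\cos x)$, whose degree is Euler's $\varphi(N)$. For $N=2^m$ they are therefore linearly independent. For $N=2p$, every integer relation is a multiple of
\[
1+2\sum_{j=1}^{(p-1)/2}(-1)^j\cos\frac{j\pi}p=0,
\]
for which $\sum|n_k|=p>9$.

In general, $\zeta=e^{ix}$ has degree $\varphi(N)$ over $\Q(i)$. If $\varphi(N)>2B$, it follows that the numbers $1$, $\cos jx$, $\sin jx$ $(1\le j\le B)$ are linearly independent over $\Q$. Hence, for fixed $B$ and large $N$, a resonant monomial is paired if all its angles are within $Bx$ of $\frac\pi2\Z$. Since $\sum\vt_j\in\pi\Z$, this applies with $B=24$ to the monomials in (A1).

Suppose that (A2) fails. After conjugation, the two outer angles $\vt,\vt'$ lie in $(0,\pi)$, and
\[
\sin\vt+\sin\vt'=n\cos x+S,\qquad \vt+\vt'\equiv\tfrac{n\pi}2+O(x)\pmod\pi ,
\]
where $n\in\Z$ and $S$ is a sum of at most $3-|n|$ terms $\pm\sin jx$ with $1\le j\le3$. For large $N$ we have $n\in\{0,1,2\}$. If $n=0$, both sines are $O(x)$. If $n=1$, then $\sin\vt+|\cos\vt|=1+O(x)$. In either case $\vt$ and $\vt'$ are within $O(x)$ of $\frac\pi2\Z$. The monomial is then paired, which is impossible in odd degree.

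If $n=2$, then $\sin\vt+\sin\vt'=2\cos x\pm\sin jx$. By concavity,
\[
2\cos y+\sin jy>2\qquad(0<y\le\pi/4,\ 1\le j\le3),
\]
which excludes the plus sign. For large $N$, the interval $[N/8,N/4]$ contains two primes congruent to $3$ modulo $4$. Their product exceeds $N$, so one of them, $\ell$, does not divide $N$. The automorphism $\zeta\mapsto\zeta^\ell$ sends $i$ to $-i$. It maps $2\cos x-\sin jx$ to $2\cos\ell x+\sin j\ell x>2$, and it maps $\sin\vt+\sin\vt'$ to a sum of two sines. This is a contradiction.
\end{proof}

Let $N$ be admissible, and let $\mathcal E$ be the subspace on which the outer modes vanish. Write
\[
u=w_1,\qquad v=\bar w_{\frac N2-1}.
\]
By (A1), the monomials of $Z_6|_{\mathcal E}$ are products of three factors $I_k$, $w_k$. The indices of the factors $w_k$ add up to $0$ modulo $N/2$, and each is congruent to $\pm1$, $\pm2$, or $\pm3$. As $N/2>9$, these representatives add up to $0$. Therefore
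\begin{equation}\label{z6}
Z_6|_{\mathcal E}=P_0+2\re(U_1+U_2),\qquad U_1=\Phi_1(u,v)\,\bar w_2,\quad U_2=\Phi_2(u,v)\,w_2\bar w_3 .
\end{equation}
Here $P_0$ is a polynomial in the $I_k$, $u\bar v$, and $\bar uv$, while $\Phi_1$ is a quadratic and $\Phi_2$ a linear form.

\begin{lemma}\label{six}
For $l=1,2$, the coefficient of $w_1w_l\bar w_{l+1}$ in $Z_6$ is a nonzero multiple of $\Gamma_l$. In particular, $\Phi_l\ne0$ if $\Gamma_l\neq0$.
\end{lemma}

The computation is carried out in Appendix \ref{appsix}.

\section{Drift along a separatrix}\label{secsep}

Let $(J,\theta)\in\R^d\times\T^d$ be action-angle variables and let $y$ vary in a symplectic surface. Consider a real analytic Hamiltonian
\[
H_\mu=H_0(J,y)+\mu P_0(J,y)+2\mu\re(U_1+U_2),\qquad U_j=P_j(J,y)e^{im_j\cdot\theta},
\]
with $m_1,m_2\in\Z^d$. Let $e\in\R^d$ satisfy $e\cdot m_1=0$ and $e\cdot m_2=1$. Assume that $H_0(J^0,\cdot)$ has a nondegenerate saddle $y^0$ with a homoclinic orbit, and put $\varpi_j=m_j\cdot\partial_JH_0(J^0,y^0)$. Along a solution of $H_0$ lying over the homoclinic orbit, write $U_j=e^{i\varpi_jt}g_j(t)$. Then $\dot g_j$ decays exponentially as $t\to\pm\infty$. We assume that
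\begin{equation}\label{mel}
\varpi_1,\varpi_2\text{ are rationally independent},\qquad \mathcal M_j:=\int_\R e^{i\varpi_jt}\dot g_j(t)\,dt\ne0\quad(j=1,2).
\end{equation}

Put $\Lambda=\log(1/\mu)$. Fix constants $c_0,C_0>0$ and a compact neighbourhood $\mathcal N$ of $\{J^0\}\times\T^d\times(\text{homoclinic loop})$. An \emph{approximate flow} assigns to each initial point in $\mathcal N$ a curve $z(\tau)$ issuing from it and depending smoothly on it. The curve is defined for $0\le\tau\le c_0\Lambda/\mu$ as long as it stays in $\mathcal N$. We require that the residual $R=\dot z-X_{H_\mu}(z)$ satisfy
\begin{equation}\label{res}
|R|\le C_0\mu^{3/2},\qquad|R'(\tau)|\le C_0\mu^{3/2}\max_{\tau_1\le\tau}|z'(\tau_1)|.
\end{equation}
The prime denotes the derivative, at fixed time, along any smooth arc of initial points.

\begin{prop}\label{sep}
Assume \eqref{mel}. There is $c>0$ such that, for all sufficiently small $\mu$, every approximate flow has a curve with $e\cdot(J(\tau)-J(0))\ge c$ for some $\tau\le c_0\Lambda/\mu$.
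\end{prop}

\begin{proof}
\emph{Step 1: Coordinates.} We use Moser's normal form at a saddle, with parameters $J$ and $\mu$ \cite{moser,cg}. It provides analytic canonical coordinates $(J,\psi,\xi,\eta)$ near the saddle, with $\psi-\theta$ independent of $\theta$, in which
\[
H_0+\mu P_0=F(J,\rho),\qquad\rho=\xi\eta .
\]
The dependence on $\mu$ is analytic and is not displayed. After interchanging or reflecting $\xi$ and $\eta$, the flow of $F$ reads
\[
\dot\psi=\nu:=\partial_JF,\qquad\dot\xi=\lambda\xi,\qquad\dot\eta=-\lambda\eta,\qquad\lambda:=|\partial_\rho F|>0,
\]
and the homoclinic orbit leaves along $\xi>0$ and returns along $\eta>0$.

Expand $e^{-im_j\cdot\psi}U_j$ in the powers $\xi^n$, $\eta^n$ $(n\geq 0)$, with coefficients depending on $(J,\rho)$. Divide these terms by $im_j\cdot\nu+n\lambda$ and $im_j\cdot\nu-n\lambda$, respectively. The divisors are bounded away from zero. After multiplying back by $e^{im_j\cdot\psi}$, we thus obtain an analytic function $\chi_j$ whose derivative along the flow of $F$ is $U_j$. The time-$\mu$ map of $\chi=2\re(\chi_1+\chi_2)$ transforms $H_\mu$ into $F+O(\mu^2)$.

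Using the flow of $F$, continue the coordinates and the $\chi_j$ along the unstable branch to a region
\[
W:\quad -\xi_0<\xi<\Xi,\quad|\eta|<\eta_0,\quad|\rho|<\rho_0
\]
whose image lies in $\mathcal N$. Put $\sigma=\log\xi$. Choose $\sigma_*$ and $\Xi>e^{\sigma_*+1}$ so large that points with $|\sigma-\sigma_*|\le1$ and small $\rho$ have returned to the original chart and lie well inside it. Such points have a second set of coordinates, marked by hats. Both charts conjugate the same flow, so
\[
\hat J=J,\qquad\hat\rho=\rho,\qquad\hat\psi=\psi+g(J,\rho),\qquad\hat\eta=k(J,\rho)e^{-\sigma},\quad k>0 .
\]
The two determinations of $\chi_j$ differ by a first integral of $F$. Hence
\[
\chi-\hat\chi=B_1\cos\phi_1+B_2\cos\phi_2,\qquad\phi_j=m_j\cdot\psi-\frac{m_j\cdot\nu}{\lambda}\,\sigma-b_j ,
\]
where $B_j\geq 0$ and $b_j$ depend on $(J,\rho)$. On the unperturbed homoclinic orbit, $e^{-i\varpi_jt}\chi_j$ converges as $t\to-\infty$, which forces
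\[
\chi_j=\frac1{i\varpi_j}\Big(e^{i\varpi_jt}g_j(t)-\int_{-\infty}^te^{i\varpi_jt_1}\dot g_j(t_1)\,dt_1\Big).
\]
The same formula, with $+\infty$ as lower limit, gives $\hat\chi_j$. Thus $B_j=2|\mathcal M_j/\varpi_j|>0$ there, and $B_j,b_j$ are analytic nearby.

Now compose the two charts with the time-$\mu$ maps of $\chi$ and $\hat\chi$, keeping the names of the variables. The formulas for $\hat\psi$ and $\hat\eta$ acquire errors $O(\mu)$, and
\begin{align}
\hat J&=J+\mu\,(B_1m_1\sin\phi_1+B_2m_2\sin\phi_2)+O(\mu^2),\label{kickJ}\\
\hat\rho&=\rho-\mu f/\partial_\rho F+O(\mu^2),\qquad f:=\sum_jB_j\,(m_j\cdot\nu)\sin\phi_j .\label{kickrho}
\end{align}
The second line follows from the first, because $F(\hat J,\hat\rho)=F(J,\rho)+O(\mu^2)$. All these errors are analytic, so the bounds also hold for their derivatives.

\smallskip
\emph{Step 2: Choice of phases.} Take $J=J^0$ and $\rho=\mu=0$. At $\phi=0$ we have $f=0$ and $\partial_\sigma f=-\lambda^{-1}\sum B_j\varpi_j^2\ne0$. Near this point the zero set of $f$ is a curve parametrized by $\phi_2$. So there is $\phi^*\in\T^2$ with
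\[
f=0,\qquad\partial_\sigma f\ne0,\qquad\sin\phi_2^*>0 .
\]
We can therefore choose $c_1,r_1>0$, $r\in(0,1)$, and a ball $\mathcal B$ around $J^0$ with the following property. If $J\in\mathcal B$, if $\rho$ and $\mu$ are small, and if $\phi$ is within $r_1$ of $\phi^*$ at $\sigma=\sigma_*$, then
\[
B_2\sin\phi_2\ge c_1\quad\text{and}\quad|\partial_\sigma f|\ge c_1\qquad\text{for }|\sigma-\sigma_*|\le r,
\]
and $f$ has opposite signs and modulus at least $c_1r/2$ at $\sigma=\sigma_*\pm r$.

Since $\varpi_1/\varpi_2$ is irrational, there is $T_0$ such that every orbit segment of duration $T_0$ of the linear flow on $\T^2$ with frequencies $\varpi_j$ is $r_1/3$-dense. After shrinking $\mathcal B$, the corresponding segments with frequencies $m_j\cdot\nu(J,\rho)$ are $r_1/2$-dense for all $J\in\mathcal B$ and small $\rho,\mu$.

\smallskip
\emph{Step 3: One passage.} Call an arc of initial points \emph{good at time $\tau_0$} if it can be parametrized by $s\in[-r,r]$ in such a way that
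\begin{itemize}
\item[(i)] at time $\tau_0$ we have $\sigma=\sigma_*+s$, $\ |\rho|+|\rho'|+|J'|\le\mu^{9/8}$, and $|\psi'|\le\mu^{1/8}$;
\item[(ii)] at time $\tau_0$ and for $s=0$, $\phi$ is within $r_1$ of $\phi^*$;
\item[(iii)] $|z'(\tau)|\le\Lambda$ for $0\le\tau\le\tau_0$.
\end{itemize}
We claim that a good arc with $J$ well inside $\mathcal B$ contains a subarc which is good at a time $\tau_0+t_0\le\tau_0+C\Lambda$. On this subarc, $J$ changes by at most $C\mu$ and $e\cdot J$ increases by at least $c_1\mu/2$. Here and below, the constants do not depend on $\tau_0$ or on the arc.

Pass to the hatted coordinates at time $\tau_0$. By (i), (ii), and \eqref{kickrho}, the function $\hat\rho/\mu$ of $s$ changes sign, and its derivative is bounded above and away from zero in modulus. Near its zero the same holds for $\hat\xi/\mu=\hat\rho/(\mu\hat\eta)$. Hence a subarc can be parametrized by $\ell\in[-2,\lambda T_0+2]$ through
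\[
\hat\xi=\mu^{5/4}e^{\ell},\qquad ds/d\ell=O(\mu^{1/4}).
\]
We drop the hats, and from now on the prime denotes $\partial_\ell$. At time $\tau_0$ we then have
\[
\rho,\ \rho',\ J'=O(\mu^{5/4}),\qquad\psi'=O(\mu^{1/4}),\qquad\sigma'=1,
\]
and $z'=O(\mu^{1/4}\Lambda)$ at all earlier times.

In $W$ the equations of motion read
\[
\dot J=R_1,\qquad\dot\rho=R_2,\qquad\dot\psi=\nu(J,\rho)+R_3,\qquad\dot\sigma=\lambda(J,\rho)+R_4/\xi .
\]
By \eqref{res}, $R_i=O(\mu^{3/2})$, and $R_i'=O(\mu^{3/2}\Lambda)$ as long as $|z'|\le\Lambda$. Since $R_4/\xi=O(\mu^{1/4})$, the variable $\xi$ grows exponentially. It reaches $\Xi$ in time $O(\Lambda)$, and $\int\xi^{-1}d\tau=O(\mu^{-5/4})$. Up to that time, $J$ and $\rho$ change by $O(\mu^{3/2}\Lambda)$, so $\eta=\rho/\xi$ stays below $\eta_0$. Integrating the equations and their $\ell$-derivatives, with $t=\tau-\tau_0$, we obtain
\begin{gather*}
\psi=\psi(\tau_0)+\nu t+o(1),\qquad\sigma=-\tfrac54\Lambda+\ell+\lambda t+o(1),\\
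\rho',\ J'=O(\mu^{5/4}),\qquad\psi'=O(\mu^{1/4}),\qquad\sigma'=1+O(\mu^{1/4}\Lambda).
\end{gather*}
In the first line, $\psi(\tau_0)$, $\nu$, and $\lambda$ may be evaluated at one fixed point of the subarc. Moreover $\xi'=\xi\sigma'$ and $\eta'=\rho'/\xi-\eta\sigma'$ are $O(1)$. Hence $z'=O(1)$, and the assumption $|z'|\le\Lambda$ remains valid throughout.

The curve with parameter $\ell$ reaches $\sigma=\sigma_*$ at
\[
t(\ell)=\lambda^{-1}\big(\tfrac54\Lambda+\sigma_*-\ell\big)+o(1).
\]
As $\ell$ runs through $[0,\lambda T_0]$, the phase $\phi$ at arrival traces, up to $o(1)$, an orbit segment of duration $T_0$ of the linear flow. It is therefore within $r_1$ of $\phi^*$ for some $\ell_0$. Put $t_0=t(\ell_0)$. The subarc on which $|\sigma-\sigma_*|\le r$ at time $\tau_0+t_0$, parametrized by $\sigma-\sigma_*$, satisfies (i)--(iii). The assertions on $J$ follow from \eqref{kickJ}, which gives $e\cdot(\hat J-J)=\mu B_2\sin\phi_2+O(\mu^2)$. This proves the claim.

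\smallskip
\emph{Step 4: Iteration.} An arc with $J=J^0$, $\rho=0$, and a suitable constant $\psi$ is good at time $0$. Apply Step 3 $\lfloor c_2/\mu\rfloor$ times, with $c_2$ so small that $J$ stays well inside $\mathcal B$ and the total time is at most $c_0\Lambda/\mu$. On the last arc, $e\cdot J$ has increased by at least $c_1c_2/3$. The chart variable $J$ differs from the original one by $O(\mu)$, so the proposition follows.
\end{proof}

\section{Proof of Theorems \ref{drift} and \ref{lower}}

Let $N$ be admissible and assume \eqref{hyp}. We apply Proposition \ref{sep} to
\[
H_\mu=(Z_4+\mu Z_6)|_{\mathcal E}.
\]
Write $\tilde1=\frac N2-1$. Where no inner mode vanishes, we take $(I_1,-\arg(u\bar v))$ as the variable $y$, and
\[
J=(I_1-I_{\tilde1},\ I_2,\ I_3,\ A_1,\ A_2,\ A_3,\ A_{\tilde1})
\]
as actions. This is a unimodular change of the usual action-angle variables. The angles conjugate to the first three actions are $-\arg v$, $-\arg w_2$, and $-\arg w_3$, and the other four do not occur in $H_\mu$. By \eqref{z4} and \eqref{z6}, $H_\mu$ has the form required in section \ref{secsep}, with
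\[
m_1=(-2,1,0,0,\dots,0),\qquad m_2=(-1,-1,1,0,\dots,0).
\]
We can choose $e$ so that $e\cdot J=I_3$.

\begin{lemma}\label{melfpu}
There is a value $J^0$ for which $H_0=Z_4|_{\mathcal E}$ has a saddle with a homoclinic orbit satisfying \eqref{mel}.
\end{lemma}

\begin{proof}
Fix $A_1=A_2=A_3=A_{\tilde1}=2$. Put $L_k=\frac12(I_k-I_{-k})$, $L=L_1$, and $G=L_1-L_{\tilde1}$, so that $G$ is a function of $J$. Up to a function of the $A_k$,
\[
H_0=\frac{d_2|w_2|^2+d_3|w_3|^2}{2N}+\kappa K,\qquad K=\frac{h_1}2|u|^2+\frac{h_2}2|v|^2+\re(u\bar v),
\]
where $\kappa=(\b-\a^2)s_2/N$, $h_1=d_1/(N\kappa)$, and $h_2=d_{\tilde1}/(N\kappa)$. Note that $h_1\ne h_2$. Since $s_1^2+s_{\tilde1}^2=1$, condition \eqref{hyp} gives
\[
|h_1+h_2|=\frac{|\b-3\a^2|}{s_2|\b-\a^2|}>2 .
\]
The equations of motion yield
\begin{equation}\label{uv}
\dot u=i\kappa L(h_1u+v),\qquad\dot v=-i\kappa(L-G)(u+h_2v),\qquad\dot w_l=i\nu_lw_l,
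\end{equation}
with $\nu_l=d_lL_l/N$ for $l=2,3$.

For $G=0$ and $\phi=\arg(u\bar v)$ we have
\[
K=(1-L^2)\Big(\frac{h_1+h_2}2+\cos\phi\Big).
\]
This function has a nondegenerate saddle at $L=0$, $\cos\phi=-\operatorname{sign}(h_1+h_2)$. One of its homoclinic orbits goes once around the cylinder in the region $0<L<1$. The saddle and this orbit persist for small $G$, and $u/v$ is not constant along the orbit.

Let $\nu_v$ be the angular velocity of $u$ and $v$ at the saddle. It vanishes for $G=0$. We have
\[
\varpi_1=2\nu_v-\nu_2,\qquad\varpi_2=\nu_v+\nu_2-\nu_3,
\]
and, up to nonzero constant factors,
\[
g_1=e^{-2i\nu_vt}\Phi_1(u,v),\qquad g_2=e^{-i\nu_vt}\Phi_2(u,v).
\]
By Lemma \ref{six}, the forms $\Phi_j$ are not zero. We claim that neither $g_j$ is constant when $G\neq0$ is small.

First let $G=0$. In the time $\tilde t=\int\kappa L\,dt$, the equations \eqref{uv} for $(u,v)$ become linear, with matrix
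\[
i\begin{pmatrix}h_1&1\\-1&-h_2\end{pmatrix}.
\]
Its eigenvalues $i\lambda_\pm$ are distinct because $|h_1+h_2|>2$. They satisfy $\lambda_++\lambda_-=h_1-h_2\ne0$ and $\lambda_+\lambda_-=1-h_1h_2$. Both eigenvectors occur in the homoclinic solution, since $u/v$ is not constant. So $g_1$ is a nontrivial combination of exponentials with the distinct frequencies $2\lambda_+$, $\lambda_++\lambda_-$, $2\lambda_-$, and $g_2$ is one with the frequencies $\lambda_\pm$. Thus $g_j$ is nonconstant for $G=0$, and hence for small $G$, unless $h_1h_2=1$ and $\Phi_j$ is a multiple of a power of $u+h_1v$.

In that remaining case, \eqref{uv} gives
\[
\frac d{dt}(u+h_1v)=i\kappa G(h_1u+v).
\]
If $g_j$ were constant for some $G\ne0$, we would have $\kappa G(h_1u+v)=\nu_v(u+h_1v)$. This relation is nontrivial, because $h_1h_2=1$ and $h_1\neq h_2$ imply $h_1^2\ne1$. It would force $u/v$ to be constant. The claim is proved.

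Fix such a $G$. The Fourier transforms of $\dot g_1$ and $\dot g_2$ are analytic and not identically zero. Up to nonzero factors, they do not depend on $(L_2,L_3)$. Since $d_2d_3\ne0$, the vector $(\varpi_1,\varpi_2)$ fills an open set as $(L_2,L_3)$ runs through $(-1,1)^2$. Almost every choice therefore satisfies \eqref{mel}.
\end{proof}

It remains to control the outer modes. In \eqref{nf}, replace $a_k$ by $\e e^{-2is_kt}a_k$, and put $\mu=\e^2$ and $\tau=\mu t$. The Hamiltonian becomes
\[
Z_4+\e Z_5+\dots+\e^5Z_9+\mu^3\tilde R(\tau,a),
\]
where $\tilde R$ and its $a$-derivatives are bounded on bounded sets, uniformly in $\tau$ and $\e$. Write $a=(z,b)$, with $z$ the inner and $b$ the outer modes.

\begin{lemma}\label{outer}
If $c_0$ is small enough, the components $z(\tau)$ of the solutions with $b(0)=0$ form an approximate flow of $H_\mu$, and $|b|\le\mu^{7/4}$ along them.
\end{lemma}

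\begin{proof}
By (A1), no $Z_j$ contains terms linear in $b$, and $Z_j|_{\mathcal E}=0$ for odd $j$. By \eqref{z4} and (A2), the terms of $Z_4+\e Z_5$ which are quadratic in $b$ commute with $|b|^2$. Thus
\[
\dot z=X_{H_\mu}(z)+O(\mu^2+|b|^2),\qquad\dot b=S(z)b+O(\mu|b|+|b|^2+\mu^3),
\]
where $S(z)$ is real linear and skew-symmetric. The remainders may be differentiated, since they are polynomials plus derivatives of $\mu^3\tilde R$.

As long as $z\in\mathcal N$ and $|b|\le\mu$, we have $\frac d{d\tau}|b|\le C\mu|b|+C\mu^3$. For $\tau\le c_0\Lambda/\mu$ and small $c_0$ this gives
\[
|b|\le C\mu^2e^{C\mu\tau}\le\mu^{7/4}.
\]
Differentiating along an arc of initial points in $\mathcal E$, we get $\frac d{d\tau}|b'|\le C\mu|b'|+C\mu^{7/4}|z'|$. Hence
\[
|b'(\tau)|\le C\mu^{3/4}e^{C\mu\tau}\max_{\tau_1\le\tau}|z'(\tau_1)|\le\max_{\tau_1\le\tau}|z'(\tau_1)| .
\]
It follows that $R=O(\mu^2)$ and $|R'|\le C\mu^{7/4}\max|z'|$, which implies \eqref{res}.
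\end{proof}

\begin{proof}[Proof of Theorem \ref{drift}]
By Proposition \ref{sep} and Lemmas \ref{melfpu} and \ref{outer}, there is a solution along which the rescaled action $I_3$ changes by at least $c$ in a time $\tau\le c_0\Lambda/\mu$, that is, $t\le2c_0\e^{-4}\log(1/\e)$. The mode $N/2+3$ is outer, so its rescaled action is at most $\mu^{7/2}$. Undoing the scaling multiplies the actions by $\e^2$, and undoing the normalization changes them by $O(\e^3)$. The energy is $O(\e^2)$. Replacing $\e$ by a fixed multiple completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
In each case $Z_5=0$. If $\a=\gamma=0$, no terms of degree three or five arise in the normalization. Otherwise Lemma \ref{adm} applies. In normalized coordinates we therefore have $\{\mathcal G,H_V\}=O(|a|^{d+4})$, and $|a|=O(\e)$ by conservation of energy. The normalization changes $\mathcal G$ by $O(\e^{d+1})$.
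\end{proof}

\section{Odd chains and chains with Dirichlet boundary conditions}\label{secodd}

For a subspace $\cR\subset\R^n$, let $\Pi_\cR$ be the orthogonal projection onto it. We say that $\cR$ has \emph{height at most $K$} if it is spanned by integer vectors of length at most $K$. We consider symmetric matrices $Q$ for which there is $\varkappa>0$ such that
\begin{equation}\label{dio}
|\Pi_\cR Qx|\ge K^{-\varkappa}|x|\qquad\text{for all }K\ge2,\ \cR\text{ of height at most }K,\ x\in\cR .
\end{equation}
Definite matrices have this property.

\begin{prop}\label{nek}
Let $H=\omega\cdot I+\frac12QI\cdot I+O(|a|^5)$ be real analytic near $0\in\mathbb C^n$, where $I_j=|a_j|^2$ and $\omega\in\R^n$ is arbitrary. If $Q$ satisfies \eqref{dio}, there is $b>0$ such that, for small $\e$, every solution with $|a(0)|\le\e$ satisfies $|I(t)-I(0)|\le\e^{2+b}$ for $|t|\le\exp(\e^{-b})$.
\end{prop}

After scaling $a$ by $\e$ and time by $\e^2$, we have $H=h(I)+f$ with $h=\e^{-2}\omega\cdot I+\frac12QI\cdot I$. We regard $a_j$ and $\bar a_j$ as independent variables. Then $f=O(\e)$ on the polydisc of radius $3$. Let $\varsigma>0$ be small, and put
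\[
M=\lfloor\e^{-\varsigma}\rfloor,\qquad K=M^2,\qquad T=e^{M/10},\qquad\Omega=\nabla h .
\]
For $\Delta>0$, let $\cR(I,\Delta)$ be the span of the $k\in\Z^n$ with $|k|\le K$ and $|k\cdot\Omega(I)|\le\Delta$.

\begin{lemma}\label{avg}
Let $\Delta=K^{-c}$ with $c\ge0$ fixed, and let $\varrho=\Delta K^{-2}$. Consider a real solution with $I^0=I(t_0)$, $|I^0|\le3/2$, and put $\cR=\cR(I^0,\Delta)$. If $\varsigma$ is small enough in terms of $c$ and $n$, the following holds for small $\e$.
\begin{itemize}
\item[(i)] $|k\cdot\Omega(I)|\ge\Delta/2$ for all $k\in\Z^n\setminus\cR$ with $|k|\le K$ and all complex $I$ with $|I-I^0|\le3\varrho$.
\item[(ii)] $I(t)-I^0$ is within $\e^{1/2}$ of $\cR$ as long as $|I(t)-I^0|\le\varrho$ and $|t-t_0|\le T$.
\end{itemize}
\end{lemma}

\begin{proof}
Item (i) follows from $\Omega(I)-\Omega(I^0)=Q(I-I^0)$. For (ii), let $\mathcal D_j$, $0\le j\le M$, be the domain
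\[
|a_i|,\ |\bar a_i|<3-j/M,\qquad|I-I^0|<(3-j/M)\varrho .
\]
We use Fourier expansions with respect to the torus action generated by $I$. Suppose that $H=h+Z+f_j$ on $\mathcal D_j$, where $Z=O(K^n\e)$ contains only harmonics in $\cR$ and $\|f_j\|\le C2^{-j}\e$. Complex rotations preserve $I$. Hence the Fourier components of $f_j$ satisfy $\|f_{j,k}\|\le e^{-|k|/(7M)}\|f_j\|$ on $\mathcal D_{j+1/2}$, and those with $|k|>K$ add up to at most $\|f_j\|/4$.

Add the components with $k\in\cR$, $|k|\le K$, to $Z$. Remove those with $k\notin\cR$, $|k|\le K$, by the time-one map of $\chi=\sum f_{j,k}/(ik\cdot\Omega(I))$. By (i), $\|\chi\|\le CK^n\Delta^{-1}\|f_j\|$. The bracket $\{h,\chi\}$ is minus the sum of the removed terms, so the size of $h$ does not enter the estimates. The boundaries of successive domains are at a distance of order at least $\varrho/M$. Cauchy's estimates therefore give
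\[
\|f_{j+1}\|\le\big(\tfrac14+\e K^{c'}\big)\|f_j\|\le\tfrac12\|f_j\|\quad\text{on }\mathcal D_{j+1},
\]
where $c'$ depends only on $c$ and $n$, and $\varsigma$ is small.

After $M$ steps the remainder is $O(2^{-M}\e)$, and the transformation is real and $\e K^{c'}$-close to the identity. Since $h+Z$ commutes with $x\cdot I$ for $x\perp\cR$, the component of $I$ orthogonal to $\cR$ changes by at most $CK^{c'}\e(1+2^{-M}T)\le\e^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nek}]
Define
\[
\Delta_n=1,\qquad\varrho_d=\Delta_dK^{-2},\qquad\Delta_{d-1}=\varrho_dK^{-\varkappa-n-1}.
\]
Choose $\varsigma$ so small that Lemma \ref{avg} applies to every $\Delta_d$ and that $\e^{1/2}=o(\varrho_0K^{-\varkappa})$. A lattice Gram determinant is at least one, so Cramer's rule gives
\begin{equation}\label{gram}
|\Pi_{\cR(I,\Delta)}\Omega(I)|\le K^n\Delta .
\end{equation}
Let $[0,T']$, $T'\le T$, be the maximal interval on which $|I(t)-I(0)|\le\varrho_n$. We prove by induction on $d$ that, if $t_0\in[0,T']$ and $\cR=\cR(I(t_0),\Delta_d)$ has dimension at most $d$, then $|I(t)-I(t_0)|<\varrho_d$ for $t_0\le t\le T'$.

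For $\cR=0$ this is Lemma \ref{avg}(ii). Otherwise, suppose that the assertion fails. Let $t_1<t_2$ be the first times after $t_0$ at which $|I(t)-I(t_0)|$ equals $\varrho_d/2$ and $\varrho_d$. By Lemma \ref{avg}(ii) and \eqref{dio},
\[
|\Pi_\cR(\Omega(I(t_1))-\Omega(I(t_0)))|\ge K^{-\varkappa}\varrho_d/4 .
\]
Hence $|\Pi_\cR\Omega(I(t_*))|>K^n\Delta_{d-1}$ for some $t_*\in\{t_0,t_1\}$. The space $\cR(I(t_*),\Delta_{d-1})$ is contained in $\cR$ by Lemma \ref{avg}(i), and it differs from $\cR$ by \eqref{gram}. The induction hypothesis gives $|I(t_2)-I(t_*)|<\varrho_{d-1}<\varrho_d/2$, a contradiction.

The case $d=n$, $t_0=0$ shows that $T'=T$ and $|I(t)-I(0)|<K^{-2}$ on $[0,T]$. Negative times are treated in the same way. Undoing the scaling proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
By \cite{hk1} and \cite[Theorem 1.3]{hk2}, both kinds of chains can be brought analytically to the form in Proposition \ref{nek}. This changes the actions by $O(\e^3)$. For $\a\ne0$, the matrix $Q$ is a positive multiple of
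\[
\mathrm{Id}+xB,\qquad x=\b/\a^2-1,
\]
where the symmetric matrix $B$ depends only on the length of the chain and the boundary conditions.

Fix $X>0$ and an integer $K\ge2$. There are at most $(2K+1)^{n^2}$ subspaces $\cR$ of height at most $K$. If $\lambda$ is an eigenvalue of $\Pi_\cR B|_\cR$, the set
\[
\{x\in[-X,X]:\ |1+x\lambda|<K^{-n^2-2}\}
\]
is empty unless $|\lambda|\ge1/(2X)$. Its measure is thus at most $4XK^{-n^2-2}$. The sum of these measures over $\lambda$, $\cR$, and $K$ is finite. By the Borel--Cantelli lemma, $Q$ satisfies \eqref{dio} for almost every $x$. The union of the exceptional sets of the countably many chains gives $\mathcal X$.

Finally, for odd $N$ the normal form of \cite{hk1} can be written as
\[
Z_4=\frac{\b-\a^2}{8N}H_2^2-\frac1{4N}\sum_kd_kI_k^2 .
\]
The Hamiltonian $H_V-\frac{\b-\a^2}{8N}H_V^2$ has the same orbits as $H_V$, up to a time change by a factor $1+O(\e^2)$. Its matrix is $Q=-\frac1{2N}\operatorname{diag}(d_k)$, which is definite for the $\a$-chain and for the $\b$-chain.
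\end{proof}

\appendix
\section{Coefficients of order six}\label{appsix}

Here we prove Lemma \ref{six}. Let $(\theta_1,\theta_2,\theta_3)=\frac\pi N(1,l,-l-1)$. The six factors of $w_1w_l\bar w_{l+1}$ have the angles $\theta_i$ and $\theta_i+\pi$. We label them $i+$ and $i-$, and also enumerate their angles as $\vt_1,\dots,\vt_6$. For a set $S$ of two, three, or four factors, put
\[
D_S=\frac{\sin^2\sum_S\vt_j}{(\sum_S\sin\vt_j)^2-\sin^2\sum_S\vt_j},
\]
with $D_S=0$ if $\sum_S\vt_j\in\pi\Z$. By resonance, $D_S=D_{S^c}$.

Let $x_i=\cot\theta_i$, $y_i=1/\sin\theta_i$, and $u_{ij}=x_ix_j-1$. Let $\{i,j,k\}=\{1,2,3\}$ and $\sigma,\sigma'=\pm$. From \eqref{three} and $\theta_1+\theta_2+\theta_3=0$ we obtain
\begin{equation}\label{D}
\begin{gathered}
D_{\{i+,i-\}}=-1,\qquad D_{\{i\sigma,j\sigma'\}}=\tfrac12(u_{ij}+\sigma\sigma'y_iy_j),\\
D_{\{i+,i-,j\sigma\}}=\frac{(x_i-x_k)^2}{4x_ix_k},\qquad D_{\{1\pm,2\pm,3\pm\}}=0 .
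\end{gathered}
\end{equation}
In particular, no denominator vanishes when $\sum_S\vt_j\notin\pi\Z$. So no set of three or four of the factors can be completed by one further factor to a resonant monomial.

\emph{Reduction to trees.} We solve the equations of \eqref{nf} over the ring $\mathbb C[\eta_1,\dots,\eta_5]/(\eta_1^2,\dots,\eta_5^2)$, treating $a_k$ and $\bar a_k$ as independent. The initial datum is linear in $\eta$, with a nonzero multiple of $\eta_j$ placed in the variable with angle $\vt_j$. By the preceding observation, $Z_4$ and $Z_5$ do not contribute. The only nonlinear term of the solution is proportional to $t\,\eta_1\cdots\eta_5$, and it comes from the monomial under consideration.

The normalizing transformation commutes with the shift. With suitably normalized data, it therefore gives
\[
r_n=\sum_{\emptyset\ne S\subset\{1,\dots,5\}}J_SE_S+c\,tE_{\{1,\dots,5\}},\qquad E_S=\prod_{j\in S}\eta_je^{i(2\vt_jn-2t\sin\vt_j)} .
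\]
Here $J_{\{j\}}=1$, and $c$ is a nonzero multiple of the coefficient we seek. Insert this expression into $\ddot r_n=V'(r_{n+1})-2V'(r_n)+V'(r_{n-1})$ and use $\sum_nr_n=0$. For $2\le|S|\le4$ we get the standard recursion for tree amplitudes,
\[
J_S=D_SF_S,\qquad F_S=\sum_{p\ge2}V^{(p+1)}(0)\sum_{\{S_1,\dots,S_p\}}J_{S_1}\cdots J_{S_p},
\]
where the inner sum runs over the partitions of $S$ into $p$ blocks. For the full set, the equation shows that $c$ is a nonzero multiple of $\Gamma:=F_{\{1,\dots,5\}}$.

Thus $\Gamma$ is a sum over trees with six labelled leaves. A vertex of valence $p$ has weight $V^{(p)}(0)$, and an inner edge separating $S$ from $S^c$ has weight $D_S$. A tree has at most one edge with three leaves on either side. Hence
\begin{equation}\label{trees}
\Gamma=\delta+\a\gamma\,\Sigma_1+\a^2\b\,\Sigma_2+\a^4\Sigma_3+\sum_{\{S,S^c\},\ |S|=3}F_SD_SF_{S^c}.
\end{equation}
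Here $\Sigma_m$ is the sum of $D_{S_1}\cdots D_{S_m}$ over all sets of $m$ disjoint pairs, and $F_S=\b+\a^2\sum_{S'\subset S,\,|S'|=2}D_{S'}$ for $|S|=3$.

\emph{Evaluation.} Let $e_1,e_2,e_3$ be the elementary symmetric functions of the $x_i$. Then $e_2=1$. With sums and products taken over $i<j$,
\[
\sum u_{ij}=-2,\qquad\sum u_{ij}^2=2-2e_1e_3,\qquad\prod u_{ij}=e_3^2-e_1e_3 .
\]
Moreover,
\[
\tfrac12\sum(x_i+x_j)^2=e_1^2-1,\qquad y_i^2y_j^2=u_{ij}^2+(x_i+x_j)^2,\qquad(y_1y_2y_3)^2=(e_1-e_3)^2 .
\]
Sorting the pairs according to \eqref{D}, we find
\begin{align*}
\Sigma_1&=-3+2\sum u_{ij}=-7,\\
\Sigma_2&=3-2\sum u_{ij}+\Big(\sum u_{ij}\Big)^2+\tfrac12\sum(x_i+x_j)^2=10+e_1^2,\\
\Sigma_3&=-1-\sum\Big(u_{ij}^2+\tfrac12(x_i+x_j)^2\Big)+\prod u_{ij}-(y_1y_2y_3)^2=-2+3e_1e_3-2e_1^2 .
\end{align*}
Put $\tilde\b=\b-2\a^2$. Then $F_{\{i+,i-,j\sigma\}}=\tilde\b+\a^2x_ix_j$. Since $x_j(x_i+x_k)=1-x_ix_k$, the last sum in \eqref{trees} equals
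\begin{align*}
&\sum_{j=1}^3(\tilde\b+\a^2x_ix_j)(\tilde\b+\a^2x_kx_j)\frac{(x_i-x_k)^2}{2x_ix_k}\\
&\qquad=\tilde\b(\tilde\b+\a^2)Y+\tilde\b\a^2(3-e_1^2)+\a^4(1-3e_1e_3),
\end{align*}
where
\[
Y=\frac{e_1}{2e_3}-\frac92=-4-\frac1{2\cos\theta_1\cos\theta_2\cos\theta_3}.
\]
In \eqref{trees} the terms containing $e_1^2$ and $e_1e_3$ cancel, and we are left with
\[
\Gamma=\delta-7\a\gamma+13\a^2\b-7\a^4+(\b-\a^2)(\b-2\a^2)Y=\Gamma_l .
\]
This proves Lemma \ref{six}. As a check, $\Gamma_l$ vanishes for the Toda potential, for which $\b=\a^2$, $\gamma=\a^3$, and $\delta=\a^4$. \qed

\end{document}
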